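\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\dq}{\overline{\partial}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\inv}{inv}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\title{Hsiang--Pati coordinates at arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a resolution of singularities, the metric of a Hermitian complex space degenerates along the exceptional divisor. Hsiang and Pati found that, for a normal surface, the resolution can be chosen so that this degeneration is monomial. The corresponding statement for general spaces, the Hsiang--Pati conjecture, was known up to dimension three. In the present paper, we prove it for complex spaces of every dimension with arbitrary singularities, and deduce an exact description of the square-integrable forms of all bidegrees in terms of a resolution.
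\end{abstract}

\maketitle

\section{Introduction}

Analysis on a singular Hermitian complex space $(X,h)$ of pure dimension $n$ usually begins with a resolution of singularities $\pi:M\to X$. This trades the singularities of the space for a degeneration of the metric $\gamma=\pi^*h$ along the exceptional divisor $E$.

For forms of bidegree $(n,q)$ and $(0,q)$, one-sided comparisons between $\gamma$ and a smooth metric go a long way. They enter the work of Pardon--Stern \cite{PS1}, {\O}vrelid--Vassiliadou \cite{OV} and Ruppenthal \cite{R1} on the $L^2$-cohomology of the $\dq$-operator, and Ruppenthal's recent study of isolated canonical Gorenstein singularities \cite{R2}. But such comparisons do not tell which forms are square-integrable. For that, one has to know $\gamma$ up to quasi-isometry, and the lack of local models for $\gamma$ is a long-standing obstacle in the analysis on singular varieties (see the introduction of \cite{GL}).

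\medskip
Locally, $\gamma$ is determined up to quasi-isometry by the {\it pulled-back cotangent sheaf} $\NN\subset\Omega^1_M$, which is generated by the differentials of the functions $f\circ\pi$, $f\in\OO_X$. Coordinates $(u_1,\dots,u_s,v_1,\dots,v_{n-s})$ centred at a point of $M$ are called {\it Hsiang--Pati coordinates} if $E=\{u_1\cdots u_s=0\}$ and $\NN$ is generated by
\begin{equation}\label{eq:HP}
d(u^{\alpha_1}),\ \dots,\ d(u^{\alpha_s}),\qquad d(u^{\beta_1}v_1),\ \dots,\ d(u^{\beta_{n-s}}v_{n-s}),
\end{equation}
where the multi-indices $\alpha_i$ are linearly independent over $\Q$, and the set of all $\alpha_i$ and $\beta_j$ is totally ordered by componentwise comparison.

Hsiang and Pati \cite{HP} introduced such coordinates for normal surfaces in order to compute their $L^2$-cohomology. Pardon and Stern \cite{PS2} gave a more conceptual treatment and used it in their Hodge theory of surfaces. The Hsiang--Pati conjecture says that every space has a resolution with such coordinates at all points; see Youssin \cite{Y} and the formulation by Belotto da Silva, Bierstone, Grandjean and Milman \cite{BBGM}. The latter authors proved it for $n\leq 3$. To our knowledge, it has remained open for $n\geq4$, even for isolated singularities. Our main result is as follows:

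\begin{thm}\label{thm:main1}
Let $X$ be a reduced complex space of pure dimension $n$. Then there is a resolution of singularities $\pi:M\to X$, biholomorphic over $X\setminus\Sing X$, such that $E=\pi^{-1}(\Sing X)$ is a divisor with simple normal crossings and $M$ has Hsiang--Pati coordinates at every point.

Isomorphisms between open subsets of such spaces lift to their resolutions. If $X$ is projective, then so is $M$.
\end{thm}

One can principalize an ideal at the same time, for example that of the singular set:

\begin{thm}\label{thm:main2}
Let in addition $\mathcal I\subset\OO_X$ be a coherent ideal with nowhere dense zero set, and put $\Sigma=\Sing X\cup V(\mathcal I)$. Then there is a resolution $\pi:M\to X$, biholomorphic over $X\setminus\Sigma$, such that $\mathcal I\OO_M$ is invertible, $E=\pi^{-1}(\Sigma)$ is a divisor with simple normal crossings, and $M$ has Hsiang--Pati coordinates at every point.
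\end{thm}

The existence of Hsiang--Pati coordinates amounts to the ideals of minors of $\NN\subset\Omega^1_M(\log E)$ being generated by single monomials \cite{BBGM}. One cannot simply principalize these ideals, because a blow-up changes $\Omega^1_M(\log E)$ and so produces new minors.

The argument is as follows. We embed $X$ locally into a manifold, which has Hsiang--Pati coordinates trivially, and resolve $X$ by blow-ups under which the {\it ambient} space keeps this property. The ambient metric then collapses at $N$ monomial rates, $N$ being the ambient dimension. To the $k$-th rate we attach the module $\DD_k$ of logarithmic vector fields which collapse at least that fast. Differentiating the equations of $X$ along $\DD_1\subset\dots\subset\DD_N$, with one step for each $k$, gives an invariant and a canonical weighted centre. Blowing up this centre preserves the order of the rates and improves the invariant. In the end, $X$ is cut out by the fastest ambient coordinates.

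Resolution by canonical weighted centres on orbifolds is due to Abramovich--Temkin--W{\l}odarczyk \cite{ATW2} and McQuillan \cite{M}. We also use its logarithmic form \cite{ATW1}, \cite{Q} and the presentation of blow-ups by torus actions \cite{W2}. The closest method we know is the principalization along a given foliation by Abramovich, Belotto da Silva, Temkin and W{\l}odarczyk \cite{ABTW}. In our problem there is no given foliation: the fast directions are only determined up to small multiples of slower ones, and they change with each blow-up. The modules $\DD_k$ and the invariant built from them are the new ingredients. All that we need about weighted centres is proved below.

\medskip
Theorem \ref{thm:main1} gives a smooth model for the metric and for the $L^2$-forms on any Hermitian complex space. Write the forms \eqref{eq:HP} as $dz_1,\dots,dz_n$, where $z_j$ is one of the functions $u^{\alpha_i}$, $u^{\beta_l}v_l$, and let $m_j$ be the corresponding monomial $u^{\alpha_i}$ or $u^{\beta_l}$. Number them so that $m_{j+1}$ divides $m_j$, and put $m_I=\prod_{j\in I}m_j$.

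\begin{thm}\label{thm:main3}
Let $(X,h)$ be a Hermitian complex space of pure dimension $n$, and $\pi:M\to X$ as in Theorem \ref{thm:main1}. Then the $m_j$ define global effective divisors $Z_1\geq\dots\geq Z_n$ on $M$. On a small neighborhood $W$ of any point, the forms $\theta_j=dz_j/m_j$ are a frame of $\Omega^1_M(\log E)$, and
\begin{equation}\label{eq:metric}
\gamma\ \sim\ \sum_{j=1}^n|dz_j|^2\ =\ \sum_{j=1}^n|m_j|^2|\theta_j|^2 .
\end{equation}
For every $(p,q)$-form $\varphi=\sum\varphi_{IJ}\,\theta_I\wedge\overline{\theta_J}$ on $W\setminus E$,
\begin{equation}\label{eq:norm}
\int_{W\setminus E}|\varphi|^2_\gamma\,dV_\gamma\ \sim\ \sum_{I,J}\int_{W\setminus E}|\varphi_{IJ}|^2\left|\frac{m_1\cdots m_n}{m_I\,m_J\,u_1\cdots u_s}\right|^2dV(u,v).
\end{equation}
\end{thm}

Note that our resolution is not constructed as a sequence of blow-ups with smooth centres. We also do not treat the real-analytic case or other ground fields, which are included in \cite{BBGM} for $n\leq3$.

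\medskip
The paper is organized as follows. Section \ref{sec:prepared} introduces the ambient spaces and their normal forms. In Section \ref{sec:inv}, we construct the invariant and the centre, and in Section \ref{sec:blowup} we blow it up. Theorems \ref{thm:main1} and \ref{thm:main2} are proved in Section \ref{sec:res}, and Theorem \ref{thm:main3} in Section \ref{sec:L2}.

\section{The cotangent sheaf on toroidal orbifolds}\label{sec:prepared}

\subsection{Toroidal orbifolds}

Let $P$ be the monoid of lattice points in a strictly convex rational polyhedral cone of full dimension. Let $V_P=\operatorname{Spec}\C[P]$, with functions $u^a$, $a\in P$. A pair $(Y,E)$ is {\it toroidal} if near each point $y$ it is isomorphic to $V_P\times\C^r$ near the origin, with $E$ the product of the toric boundary of $V_P$ and $\C^r$ (cf.\ \cite{KKMS}). We call $(u,v)$ {\it coordinates} at $y$, where $v$ are the coordinates of $\C^r$.

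Every germ at $y$ is a convergent sum of {\it terms} $c\,u^av^b$, and each partial sum over a set of terms converges too. A {\it monomial} is a unit times some $u^a$, or equivalently a germ without zeros outside $E$. We obtain new coordinates if we multiply the $u^a$ by units depending multiplicatively on $a$, and replace $v$ by germs $v'$ vanishing at $y$ with $\partial v'/\partial v$ invertible at $y$.

The forms $d\log u^a$ and $dv_i$ generate the sheaf $\Omega=\Omega^1_Y(\log E)$, which is locally free of rank $N=\dim Y$. Its dual $\Theta$ is the sheaf of logarithmic vector fields. These preserve every ideal generated by monomials.

A {\it toroidal orbifold} is a complex analytic Deligne--Mumford stack $Y$ with a divisor $E$ which near each point $y$ has the form $[U/G]$. Here $U$ is toroidal, and $G$ is a finite abelian group which fixes $y$, acts freely outside $E$, and acts by characters on the $u^a$ and $v_i$ for suitable coordinates. By coordinates we always mean such $G$-eigenfunctions. Local computations take place on $U$, and $\mm$ denotes the maximal ideal at $y$.

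\subsection{Prepared orbifolds}

Let $\sigma$ be a holomorphic map from a toroidal orbifold $Y$ to a complex space. Let $\NN\subset\Omega$ be generated by the differentials of the functions pulled back by $\sigma$.

\begin{defn}
$Y$ is {\it prepared} if near each point there are a frame $\theta_1,\dots,\theta_N$ of $\Omega$ and monomials $m_1,\dots,m_N$ such that
\[
\NN=\bigoplus_{j=1}^N\OO\,m_j\theta_j,\qquad m_{j+1}\mid m_j .
\]
The dual frame $\xi_1,\dots,\xi_N$ of $\Theta$ is then called {\it adapted}.
\end{defn}

So, $\xi_1$ is the direction which collapses fastest. If $\FF_k$ is the ideal of $k\times k$ minors of $\NN\subset\Omega$, then
\begin{equation}\label{eq:minors}
\FF_{N-k+1}=(m_k\cdots m_N).
\end{equation}
Hence the $m_k$ are unique up to units, and the modules
\[
\DD_k:=\{\xi\in\Theta:\ \langle\xi,\NN\rangle\subset(m_k)\}
\]
are intrinsic. For an adapted frame,
\begin{equation}\label{eq:Dk}
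\DD_k=\bigoplus_{j<k}\OO\,\xi_j\ \oplus\ \GG_k,\qquad\text{where}\quad\GG_k:=\bigoplus_{l\geq k}\OO\,\frac{m_k}{m_l}\,\xi_l .
\end{equation}
The module $\GG_k$ depends on the frame.

\subsection{Hsiang--Pati coordinates}

On a prepared orbifold, {\it Hsiang--Pati coordinates} at $y$ are coordinates $(u,v)$ with a division of $1,\dots,N$ into {\it logarithmic} and {\it free} indices, subject to the following conditions. The $v_j$ are numbered by the free indices. We have $m_j=u^{\alpha_j}$, and the $\alpha_j$ with $j$ logarithmic are a basis of the $\Q$-span of $P$. The functions
\[
z_j=m_j\quad(j\text{ logarithmic}),\qquad z_j=m_jv_j\quad(j\text{ free})
\]
are $G$-invariant, and their differentials generate $\NN$. On a manifold, this is the notion from the introduction.

The forms $\theta_j=dz_j/m_j$ are then a frame of $\Omega$, with adapted dual frame $\xi_j$. If $j$ is free, $\xi_j=\partial/\partial v_j$. If $j$ is logarithmic, $\xi_j=z_j\partial/\partial z_j$ is {\it diagonal}: it multiplies each term by a constant. In particular,
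\begin{equation}\label{eq:delta}
\xi_lv_j\equiv\delta_{lj}\mod v_j,
\end{equation}
\begin{equation}\label{eq:Gk}
\GG_k=\{\xi\in\DD_k:\ \xi z_j=0\text{ for }j<k\}.
\end{equation}
For manifolds, the following lemma is contained in \cite{BBGM}.

\begin{lem}\label{lem:normal}
A prepared orbifold has Hsiang--Pati coordinates at every point.
\end{lem}

\begin{proof}
We use descending induction on $k$. Suppose that we have coordinates and invariant functions $z_l$, $l>k$, with $dz_l\in\NN$, each of the form $m_l$ or $m_lv_l$. Here the $v_l$ are distinct coordinates, and the exponents $\alpha_l$ of the functions of the first form are linearly independent. For $k=0$ this proves the lemma, because then the $dz_l$ generate a submodule of $\NN$ with the same determinant.

Let $k\geq1$. Complete the forms $\theta_l=dz_l/m_l$, $l>k$, to a frame of $\Omega$ by the differentials of the remaining coordinates $v$ and by some forms $d\log u^a$. Let $\eta_1,\dots,\eta_N$ be the dual frame. Each $\eta_j$ is diagonal or of the form $\partial/\partial v$.

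Let $f$ be a function pulled back by $\sigma$. Applying \eqref{eq:minors} to the minors of $df,dz_{l+1},\dots,dz_N$ for $l\geq k$ gives
\begin{equation}\label{eq:div}
\eta_lf\in(m_l)\quad(l>k),\qquad\eta_if\in(m_k)\quad(i\leq k).
\end{equation}
By preparedness, $\NN$ contains $m_k\theta$ for $N-k+1$ forms $\theta$ that are independent at $y$. They cannot all lie in the span of $\theta_{k+1},\dots,\theta_N$ at $y$. So we can choose $f$ and $j\leq k$ such that $\eta_jf/m_k$ is a unit.

Let $f_0$ be the sum of those terms of $f$ which are killed by $\eta_1,\dots,\eta_k$. By \eqref{eq:div}, all other terms of $f$ are divisible by $m_k$, and $\eta_lf_0\in(m_l)$ for $l>k$. Thus $df_0\in\NN$. The function $z_k:=f-f_0=m_kg$ is invariant, and $dz_k\in\NN$.

If $g(y)=0$, then $\eta_jg$ is a unit. So $\eta_j$ is the derivative in one of the remaining coordinates $v$, and we replace that coordinate by $v_k:=g$.

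If $g(y)\neq0$, then $g$ is invariant and $m_k$ is not killed by all of $\eta_1,\dots,\eta_k$. Hence there is a rational linear form $\ell$ with $\ell(\alpha_k)=1$ and $\ell(\alpha_l)=0$ for the logarithmic $l>k$. Replace $u^a$ by $g^{\ell(a)}u^a$, and $v_l$ by $g^{-\ell(\alpha_l)}v_l$ for the free $l>k$. The $z_l$, $l>k$, keep their form, and $z_k$ becomes $u^{\alpha_k}$.
\end{proof}

\section{An invariant for ideals on prepared orbifolds}\label{sec:inv}

In this section, $Y$ is a prepared orbifold of dimension $N$, and $I\subset\OO_Y$ is a coherent ideal. Vectors in $\Q_{\geq0}^N$ are ordered lexicographically.

\subsection{Filtrations}

A {\it filtration} at $y$ is a decreasing family $J=(J_\lambda)_{\lambda\in\Q}$ of ideals of $\OO_y$ with $J_\lambda=\OO_y$ for $\lambda\leq0$ and $J_\lambda J_\mu\subset J_{\lambda+\mu}$. It is {\it proper} if $J_\lambda\subset\mm$ for all $\lambda>0$.

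Let $w\geq0$. A field $\xi\in\Theta$ has {\it order $\leq w$} on $J$ if $\xi J_\lambda\subset J_{\lambda-w}$ for all $\lambda$. These fields form a module. If $\xi$ has order $\leq w$ and $c\in J_{w-w'}$ with $w'\geq0$, then $c\xi$ has order $\leq w'$. We say that $J$ has {\it type} $\omega\in\Q_{\geq0}^N$ if, for some adapted frame, $\GG_k$ has order $\leq\omega_k$ on $J$ for all $k$.

Now fix an adapted frame and $\omega$. Let $R^k$ be the smallest filtration with $I\subset R^k_1$ on which $\GG_j$ has order $\leq\omega_j$ for all $j\leq k$. It can be described explicitly. Call the fields $(m_j/m_l)\xi_l$, $l\geq j$, the {\it letters of step $j$}, and give them the weight $\omega_j$. A {\it word} $W$ is a composition of letters, each labelled by its step, and $|W|$ is the sum of their weights. By the Leibniz rule, $R^k$ is generated by the elements $Wf$ in degree $1-|W|$, where $f\in I$ and $W$ is a word in letters of steps $\leq k$. So $R^k$ is proper at $y$ if and only if $Wf(y)=0$ for all these $W$ and $f$ with $|W|<1$.

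\subsection{Test systems}

\begin{defn}
A {\it test system of weight $\omega$} for $I$ on an open set consists of an adapted frame $\xi$ and of functions $v_j$, given for the indices with $\omega_j>0$, which satisfy \eqref{eq:delta} and $v_j\in R^j_{\omega_j}$ at every point of that set.
\end{defn}

The next lemma will give the uniqueness of the centre, the semicontinuity of the invariant, and its improvement under blow-up.

\begin{lem}\label{lem:key}
Let $(\xi,v)$ be a test system of weight $\omega$ near $y$. Let $J$ be a proper filtration at $y$ of type $\omega'$ with $I\subset J_1$. Then $\omega'\geq\omega$. If $\omega'=\omega$, then $R^N\subset J$.
\end{lem}

\begin{proof}
Assume $\omega'\leq\omega$. We show by induction on $k$ that $\omega'_k=\omega_k$, and that the module $\GG_k$ of the frame $\xi$ has order $\leq\omega_k$ on $J$. This implies both claims.

Suppose this holds for all $j<k$. Then $\lambda:=\omega_k'\leq\omega_k$ and $R^{k-1}\subset J$. Put $A=\{j<k:\omega_j>\lambda\}$, so that $v_j\in J_{\omega_j}\subset\mm$ for $j\in A$. Let $\mathcal E\subset\DD_k$ be the submodule of fields of order $\leq\lambda$ on $J$.

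Apply \eqref{eq:Dk} to a frame for which $J$ has type $\omega'$. It shows that the image of $\mathcal E$ in $\DD_k/\mm\DD_k$ has codimension at most $|A|$. Consider the linear map
\[
\DD_k/\mm\DD_k\longrightarrow\C^A,\qquad\eta\longmapsto\big(\eta v_j(y)\big)_{j\in A}.
\]
It kills $\mathcal E$, because $J$ is proper. It sends the $\xi_j$, $j\in A$, to the standard basis. By Nakayama's lemma,
\[
\DD_k=\mathcal E+\sum_{j\in A}\OO\,\xi_j .
\]
Write a field in $\GG_k$ as $\eta+\sum_{j\in A}c_j\xi_j$ with $\eta\in\mathcal E$, and apply it to $v_i$ for $i\in A$. By \eqref{eq:delta}, we get $c_i\equiv-\eta v_i$ modulo $v_i$, and so $c_i\in J_{\omega_i-\lambda}$. Hence $c_i\xi_i$ has order $\leq\lambda$. This shows that $\GG_k$ has order $\leq\lambda\leq\omega_k$, and so $R^k\subset J$.

If $\omega_k=0$, then $\lambda=0$. Otherwise $v_k\in J_{\omega_k}\subset\mm$, and $\xi_kv_k$ is a unit which lies in $J_{\omega_k-\lambda}$. As $J$ is proper, $\lambda=\omega_k$.
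\end{proof}

\subsection{Construction of the centre}

We need two ways of discarding terms.

\begin{lem}\label{lem:proj}
Fix Hsiang--Pati coordinates at $y$, a filtration $J$, and $f\in J_\lambda$.
\begin{enumerate}
\item If $j$ is free, $\xi_j$ has order $\leq w$ and $v_j\in J_w$, then $f|_{v_j=0}\in J_\lambda$.
\item If $j$ is logarithmic and $\xi_j$ has order $\leq0$, then the sum of the terms of $f$ with a given eigenvalue under $\xi_j$ lies in $J_\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
By Krull's intersection theorem, we may argue modulo a power of $\mm$. For (1), use $f|_{v_j=0}=\sum_i(-v_j)^i\,\xi_j^if/i!$. In (2), the projection is a polynomial in $\xi_j$ modulo each power of $\mm$.
\end{proof}

\begin{prop}\label{prop:centre}
Let $y\in V(I)$. Then there are Hsiang--Pati coordinates at $y$, a vector $\omega\in\Q_{\geq0}^N$ and a neighborhood $U$ of $y$ with the following properties.
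\begin{enumerate}
\item[(a)] We have $\omega_j=0$ for all logarithmic $j$. The frame $\xi$ and the $v_j$ with $\omega_j>0$ are a test system of weight $\omega$ on $U$.
\item[(b)] On $U$, the filtration $R^N$ is generated by these $v_j$ in degrees $\omega_j$ and by finitely many monomials $q_i=u^{a_i}$, $a_i\neq0$, in degrees $\lambda_i>0$. If $d$ is the least common denominator of the $\omega_j$, then $d\lambda_i\in\Z$.
\item[(c)] Each $\omega_k$ is $0$ or of the form $w/t$, where $t$ is a positive integer and $w\in(0,1]$ lies in the group generated by $1,\omega_1,\dots,\omega_{k-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Start with any Hsiang--Pati coordinates. The filtration $R^0$ is proper at $y$. Suppose that $\omega_1,\dots,\omega_{k-1}$ and the coordinates have been chosen so that $R^{k-1}$ is proper, and so that each $j<k$ with $\omega_j>0$ is free and satisfies $v_j\in R^j_{\omega_j}$.

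\smallskip
{\it Step 1: The weight.} Consider all $f\in I$ and all words $W$ in letters of steps $\leq k$ with $Wf(y)\neq0$. Let $t$ be the number of letters of step $k$ in $W$, and let $1-w$ be the total weight of the other letters. If $t=0$, then $w\leq0$, since $R^{k-1}$ is proper. Define $\omega_k$ as the largest of $0$ and of the numbers $w/t$ with $t\geq1$. This maximum exists, because the positive $w$ lie in a finite set. Then $R^k$ is proper and (c) holds. If $\omega_k=0$, we go on to $k+1$.

\smallskip
{\it Step 2: An element of maximal contact.} Let $\omega_k>0$. Choose $W$ and $f$ which attain the maximum, so that $|W|=1$. We may take for $f$ a $G$-eigenfunction. All letters preserve the ideal generated by the $u^a$, $a\neq0$. So each letter of $W$ has coefficient $m_j/m_l=1$.

Diagonal letters only multiply terms by constants. Deleting them therefore leaves a word $W'$ with $W'f(y)\neq0$. As $R^k$ is proper, $|W'|=1$, and so no letter of step $k$ was deleted. The letters of $W'$ commute. Hence $W'=\xi_lW''$, where $\xi_l$ is a letter of step $k$, the index $l\geq k$ is free, and $m_l=m_k$. Interchange the indices $k$ and $l$. Then $k$ is free, and
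\[
g:=W''f\in R^k_{\omega_k},\qquad\frac{\partial g}{\partial v_k}(y)\neq0 .
\]

\smallskip
{\it Step 3: A new coordinate.} Let $\tilde g$ be the sum of those terms $\mu$ of $g$ for which $\xi_j(m_k\mu)=0$ for all $j<k$. For free $j$, this condition says that $\mu$ does not contain $v_j$. For logarithmic $j$, it prescribes an eigenvalue. So $\tilde g\in R^k_{\omega_k}$ by Lemma \ref{lem:proj}.

Since $\xi_j(m_kv_k)=0$ for $j<k$, the term $cv_k$, $c\neq0$, of $g$ survives in $\tilde g$. Thus $\tilde g$ can replace the coordinate $v_k$, and it has the same $G$-character. Moreover, $d(m_k\tilde g)$ is a combination of the $m_k\theta_l$, $l\geq k$, in which the coefficient of $m_k\theta_k$ is a unit. As $m_l\mid m_k$, the new coordinates are again Hsiang--Pati coordinates.

By \eqref{eq:Gk}, neither this change nor the interchange in Step 2 affects $\GG_j$ or $R^j$ for $j\leq k$. This completes the induction.

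\smallskip
{\it Step 4: Generators.} Now each $\xi_j$ has order $\leq\omega_j$ on $R=R^N$. Let $f\in R_\lambda$ have a non-zero term $cu^av^b$. Differentiate $b$ times, set $v=0$, and project onto a joint eigenspace of the diagonal fields, which separate the $u^a$. Lemma \ref{lem:proj} gives $u^a\in R_{\lambda-\langle b,\omega\rangle}$. So $R$ is generated by the $v_j$ and by monomials. It is also generated in the finitely many degrees in $\frac1d\Z\cap(0,1]$. Hence finitely many monomials $q_i$ suffice, and they are non-units because $R$ is proper.

Finitely many relations express $v_j\in R^j_{\omega_j}$ and $q_i\in R^N_{\lambda_i}$ through words. Finitely many more say that the filtration generated by the $v_j$ and $q_i$ contains $I$ in degree $1$, and that $\GG_k$ has order $\leq\omega_k$ on it. All these relations hold on a neighborhood $U$ of $y$. This gives (a) and (b).
\end{proof}

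\subsection{The invariant}

\begin{thm}\label{thm:inv}
Let $y\in V(I)$. Among the types of proper filtrations $J$ at $y$ with $I\subset J_1$, there is a smallest one, $\inv_y(I)$. Among the proper filtrations of this type with $I\subset J_1$, there is a smallest one, the {\em centre} of $I$ at $y$. They are $\omega$ and $R^N$ from Proposition \ref{prop:centre}. Moreover:
\begin{enumerate}
\item On $U\cap V(I)$, we have $\inv(I)\geq\omega$. Equality holds exactly on the common zero set of the generators $v_j$, $q_i$, and there the centre is $R^N$.
\item If $I\subset I'$ and $y\in V(I')$, then $\inv_y(I')\geq\inv_y(I)$.
\item For fixed $N$, the possible values of $\inv$ contain no infinite strictly increasing sequence.
\end{enumerate}
\end{thm}

\begin{proof}
The filtration $R^N$ has type $\omega$, and it is proper exactly at the common zeros of its generators. So the first assertions and (1) follow from Lemma \ref{lem:key}, applied at the points of $U$. Statement (2) is clear from the definition. For (3), note that once $\omega_1,\dots,\omega_{k-1}$ are fixed, the values allowed for $\omega_k$ by (c) contain no infinite strictly increasing sequence.
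\end{proof}

So, the invariant and the centre are intrinsic, and {\it small} values mark the worst points.

\begin{exa}
Let $z_1=u^2v_1$, $z_2=uv_2$, $z_3=u$ and $I=(v_2-v_1^2)$. The surface $V(I)$ is smooth and transversal to $E$, but it is not prepared: it has $\FF_2=u^2(u,v_1)$. The letters of step $1$ are $\partial/\partial v_1$, $u\,\partial/\partial v_2$ and $u\xi_3$. One finds $\inv_0(I)=(\frac12,1,0)$. The centre is generated by $v_1$ and $u$ in degree $\frac12$ and by $v_2$ in degree $1$. It is the letter $u\,\partial/\partial v_2$ which puts $u$ into the centre, and this keeps $v_2$ from overtaking $v_1$ after the blow-up.
\end{exa}

\section{Blowing up the centre}\label{sec:blowup}

Let $Y$ be prepared, and let $I$ have nowhere dense zero set. Suppose that $\inv(I)$ attains its minimum $\omega$ on $V(I)$, and let $C$ be the set where it does so. By Theorem \ref{thm:inv}, $C$ is a closed analytic set. The centres at its points glue to a filtration $J$ of $\OO_Y$ by coherent ideals, which is trivial outside $C$.

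Let $d$ be the least common denominator of the $\omega_j$. Let $B$ be the normalized analytic spectrum of the graded algebra
\[
\bigoplus_{i\in\Z}J_{i/d}\,s^{-i}\ \subset\ \OO_Y[s,s^{-1}],
\]
and let $B_+\subset B$ be the complement of the common zeros of the summands with $i>0$. The weighted blow-up of $J$ is the proper map
\[
\rho:\ Y'=[B_+/\C^*]\longrightarrow Y .
\]
It is an isomorphism outside $C$, and $\rho^{-1}(C)=\{s=0\}$. Put $E'=\rho^{-1}(E\cup C)$. Since $I\subset J_1$, we have the ideal $I'=s^{-d}I\OO_{Y'}$.

\begin{thm}\label{thm:blowup}
$(Y',E')$ is a prepared orbifold, and $\inv(I')>\omega$ at every point of $V(I')$.
\end{thm}

\begin{proof}
Outside $C$ there is nothing to prove. So we work over a neighborhood $U$ of a point of $C$ as in Proposition \ref{prop:centre}. Put
\[
w_j=d\omega_j,\qquad v_j'=s^{-w_j}v_j,\qquad q_i'=s^{-d\lambda_i}q_i .
\]

{\it Step 1: Charts.} Let $P'$ be the saturation of the monoid generated by the $u^a$, $s$ and the $q_i'$. Then $B$ is an open subset of $V_{P'}\times\C^r$, with coordinates $v_j'$ on the second factor, and $G\times\C^*$ acts by characters. The set $B_+$ is covered by the orbits through the slices $\{h=1\}$, where $h$ is one of the $q_i'$ or one of the $v_j'$ with $w_j>0$. Each slice is toroidal, and the subgroup preserving it is finite. These slices are charts which make $(Y',E')$ a toroidal orbifold.

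\smallskip
{\it Step 2: $Y'$ is prepared.} Put $m_j'=s^{w_j}m_j$ and $\theta_j'=s^{-w_j}\theta_j$. Then
\[
\theta_j'=d\log m_j\quad(j\text{ logarithmic}),\qquad\theta_j'=dv_j'+v_j'\,d\log m_j'\quad(j\text{ free}).
\]
So the $\theta_j'$ and $ds/s$ are a frame of the logarithmic cotangent sheaf of $B$. The generator $\zeta$ of the $\C^*$-action kills the $\theta_j'$, while $\zeta s/s$ and $\zeta h/h$ are non-zero constants. Hence the $\theta'_j$ restrict to a frame of $\Omega$ on each slice. We have $\NN_{Y'}=\bigoplus\OO\,m_j'\theta_j'$.

It remains to see that $m_l'\mid m_j'$ for $l>j$. This is clear if $\omega_l\leq\omega_j$. Otherwise $l$ is free and $v_l\in J_{\omega_l}$. Since $\GG_j$ has order $\leq\omega_j$ on $J$,
\[
\frac{m_j}{m_l}=\frac{m_j}{m_l}\,\xi_lv_l\ \in\ J_{\omega_l-\omega_j}.
\]
Thus $m_j/m_l$ is divisible by $s^{w_l-w_j}$ on $Y'$, as required. So $Y'$ is prepared, with adapted frame $\xi_j'=s^{w_j}\xi_j$. The letters of step $j$ on $Y'$ are the $s^{w_j}\eta$, where $\eta$ runs through the letters of step $j$ on $Y$.

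\smallskip
{\it Step 3: The invariant improves.} The fields $\xi_l'$ are logarithmic, so $\xi_l's/s$ is holomorphic. Hence \eqref{eq:delta} gives
\begin{equation}\label{eq:delta2}
\xi_l'v_j'\equiv\delta_{lj}\mod v_j' .
\end{equation}
Let $R'^k$ be the filtrations attached to $I'$, $\xi'$ and $\omega$. We claim that
\begin{equation}\label{eq:transform}
s^{-d\lambda}R^k_\lambda\subset R'^k_\lambda\qquad\text{for }\lambda\in\tfrac1d\Z,\ \lambda>0 .
\end{equation}
It is enough to check this on the generators $Wf$, by induction on the length of $W$. For the empty word it is the definition of $I'$. Suppose $g'=s^{-d\lambda}g\in R'^k_\lambda$. Let $\eta$ be a letter of step $j\leq k$, and $\eta'=s^{w_j}\eta$. Then
\[
s^{-d(\lambda-\omega_j)}\,\eta g\ =\ \eta'g'+d\lambda\,\frac{\eta's}{s}\,g'\ \in\ R'^k_{\lambda-\omega_j},
\]
which proves \eqref{eq:transform}.

By \eqref{eq:delta2} and \eqref{eq:transform}, $(\xi',v')$ is a test system of weight $\omega$ for $I'$ on the whole slice. Also by \eqref{eq:transform}, the filtration $R'^N$ contains $h=1$ in a positive degree. So it is not contained in any proper filtration. Lemma \ref{lem:key} now gives $\inv(I')>\omega$.
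\end{proof}

\section{Resolution of the cotangent sheaf}\label{sec:res}

In this section, we prove Theorems \ref{thm:main1} and \ref{thm:main2}. The invariant recognizes the end of the process as follows. Let $\omega^c=(1,\dots,1,0,\dots,0)$, with $c$ entries equal to $1$.

\begin{lem}\label{lem:end}
Let $X$ be a reduced closed subspace of pure codimension $c$ in a prepared orbifold, with ideal $I$, and let $y\in X$. The following are equivalent:
\begin{enumerate}
\item $\inv_y(I)=\omega^c$.
\item $X=\{v_1=\dots=v_c=0\}$ in suitable Hsiang--Pati coordinates at $y$.
\item Near $y$, there are an adapted frame and generators $v_1,\dots,v_c$ of $I$ which satisfy \eqref{eq:delta}.
\end{enumerate}
If they hold, then $(X,E\cap X)$ is a prepared orbifold near $y$.
\end{lem}

\begin{proof}
For the weight $\omega^c$, we have $R^j_1=I$ for $j\leq c$. If (1) holds, the coordinates of Proposition \ref{prop:centre} therefore satisfy $v_1,\dots,v_c\in I$. Their zero set is irreducible at $y$ and has the same dimension as $X$. This gives (2), and (2) implies (3).

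Under (3), we have a test system of weight $\omega^c$, and the filtration by the powers of $I$ is proper and has type $\omega^c$. So (1) follows from Lemma \ref{lem:key}.

Finally, under (2), the forms $\theta_j$, $j>c$, restrict to a frame of $\Omega_X^1(\log E)$, and the $m_j\theta_j$, $j>c$, generate $\NN_X$.
\end{proof}

\subsection{A prepared orbifold over $X$}\label{ssec:orb}

Assume for now that $X$ is a closed subspace of codimension $c$ in a manifold $Y_0$. Fix a compact set $K\subset X$. All spaces are considered as germs along the preimage of $K$. With $E=\emptyset$ and $\sigma=\mathrm{id}$, the manifold $Y_0$ is prepared, with all $m_j=1$.

Suppose we have reached a prepared orbifold $Y\to Y_0$ whose divisor $E$ lies over $\Sing X$, and which is isomorphic to $Y_0$ outside $E$. Let $\widetilde X\subset Y$ be the strict transform of $X$, and $I$ its ideal. By Lemma \ref{lem:end}, a point of $\widetilde X\setminus E$ has invariant $\omega^c$ if and only if it is a regular point of $X$. These points are dense in $\widetilde X$. So $\inv(I)\leq\omega^c$ everywhere, by Theorem \ref{thm:inv}(1).

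By compactness and the same theorem, $\inv(I)$ has a minimum $\omega$. If $\omega<\omega^c$, we blow up as in Section \ref{sec:blowup}. The set $C$ lies over $\Sing X$. The ideal of the new strict transform contains $I'$, so the minimum increases strictly by Theorems \ref{thm:blowup} and \ref{thm:inv}(2).

By Theorem \ref{thm:inv}(3), we reach $\omega=\omega^c$ after finitely many steps. By Lemma \ref{lem:end}, the strict transform is then a prepared orbifold
\[
\mathcal X\longrightarrow X .
\]
This map is proper, and it identifies $\mathcal X\setminus E$ with $X\setminus\Sing X$.

For Theorem \ref{thm:main2}, we continue on $\mathcal X$ itself. Apply Theorem \ref{thm:blowup} to $I=\mathcal I\OO_{\mathcal X}$, then to $I'$, and so on. By Theorem \ref{thm:inv}(3), we arrive at the unit ideal. Then the pull-back of $\mathcal I$ is invertible, and $E$ is the preimage of $\Sigma$. We denote the result by $\mathcal X$ again. In the case of Theorem \ref{thm:main1}, put $\Sigma=\Sing X$.

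\subsection{Removing the toric and orbifold singularities}\label{ssec:smooth}

We use canonical desingularization in the following form \cite{BM}, \cite{W1}.
\begin{enumerate}
\item[(A)] A reduced complex space has a resolution which is biholomorphic over the regular locus.
\item[(B)] Let $\mathcal J$ be a coherent ideal with nowhere dense zero set on a manifold. There is a smooth modification, biholomorphic outside $V(\mathcal J)$, on which $\mathcal J$ generates the ideal of a divisor whose support has simple normal crossings.
\end{enumerate}
Over relatively compact open sets, both are finite sequences of blow-ups. The whole sequence is compatible with local isomorphisms, which in (B) are required to preserve $\mathcal J$.

Let $X_1$ be the coarse space of $\mathcal X$. Apply (A) to $X_1$, and then (B) to the pull-back of the ideal of its boundary. We obtain a manifold $M_1\to X_1$, isomorphic to $X$ outside $\Sigma$. The preimage $E$ of $\Sigma$ has simple normal crossings.

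\smallskip
{\it Claim. Near each point of $M_1$, there are a frame $\theta_j$ of $\Omega^1_{M_1}(\log E)$ and monomials $n_j$ such that $\NN=\bigoplus\OO\,n_j\theta_j$.}

\smallskip
Take Hsiang--Pati coordinates at a point of $\mathcal X$ (Lemma \ref{lem:normal}). They identify $X_1$ locally with the toric variety $V/G$, where $V=V_P\times\C^r$. The $z_j$ are characters of its torus, and their exponents are linearly independent. By averaging over $G$, the $dz_j$ and the differentials of the functions from $X$ generate the same module over $\OO_{V/G}$. So the $dz_j$ generate $\NN$ on $M_1$.

The centres used in (A) and (B) are invariant under the torus, and hence are defined by monomial ideals. So $M_1$ is, over this neighborhood, a smooth toric modification of $V/G$. Its toric divisors are the components of $E$ and the strict transforms $H_j$ of the sets $\{v_j=0\}$. Since $G$ acts freely outside the boundary, $z_l$ has order $\delta_{jl}$ along $H_j$.

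In a toric chart with coordinates $t_i$, we therefore have $z_j=n_jt_{i(j)}$ if $H_j=\{t_{i(j)}=0\}$ meets the chart, and $z_j=n_j$ otherwise. Here $n_j$ is a monomial in the variables defining $E$. The forms $\theta_j=dz_j/n_j$ are logarithmic along $E$. Their wedge product is a non-zero constant times $\prod t_{i(j)}\cdot\bigwedge_i dt_i/t_i$, which generates $\Omega^n_{M_1}(\log E)$. This proves the Claim.

\smallskip
It remains to order the $n_j$. The ideals of minors $\FF_k$ are defined globally on $M_1$, and locally $\FF_k$ is generated by the products of $k$ of the $n_j$. Apply (B) to the product of the ideal of $E$ and all the $\FF_k$, and call the result $M$.

In coordinates where $E=\{t_1\cdots t_s=0\}$, this product is invariant under scaling $t_1,\dots,t_s$ and under translating the other variables. Hence $M\to M_1$ is locally a toric modification of $\C^s$ times the identity of $\C^{n-s}$. Under such a map, the logarithmic cotangent sheaf pulls back isomorphically. So the Claim still holds on $M$, and now all $\FF_k$ are invertible.

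Since $\FF_1$ is invertible, one of the $n_j$ divides all the others. Since $\FF_2$ is invertible, one of the remaining $n_j$ divides the rest, and so on. Thus $M$ is prepared, and Lemma \ref{lem:normal} provides Hsiang--Pati coordinates at every point. In the case of Theorem \ref{thm:main2}, the ideal $\mathcal I\OO_{\mathcal X}$ is locally generated by one function from $X$. By averaging, the same holds on $X_1$, and so on $M$.

If $X$ is projective, take $K=X$ and a projective space for $Y_0$. Each weighted blow-up is a projective morphism on coarse spaces, since $-\{s=0\}$ is relatively ample. So $M$ is projective.

\subsection{Independence of the embedding}

To finish the proofs, we show that the germ of $M$ over a point $x\in X$ depends only on the germ of $X$ (and of $\mathcal I$) at $x$. The local resolutions then glue, and local isomorphisms lift. Indeed, the identifications are unique, as they are the identity on a dense open set.

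The germ of $M$ over $x$ does not depend on $K$. A blow-up whose centre misses the fibre over $x$ is trivial over a neighborhood of $x$. Any other one is the blow-up prescribed for $K=\{x\}$.

Every local embedding of $X$ is isomorphic to a minimal one followed by $Y_0\cong Y_0\times\{0\}\subset Y_0\times\C^t$. So it suffices to compare the processes of Section \ref{ssec:orb} for $Y_0$ and for $\widehat Y_0=Y_0\times\C$. Number the directions of the larger space by $0,\dots,N$. We show by induction that, at every stage, $Y$ is a hypersurface in $\widehat Y$ which at each of its points is given by $v_0=0$ in Hsiang--Pati coordinates. This is clear at the start.

Carry out the proof of Proposition \ref{prop:centre} on $\widehat Y$, beginning with such coordinates. As $v_0$ vanishes on $\widetilde X$, we get $\omega_0=1$, and we can keep $v_0$. A word of weight less than $1$ then contains no letter of step $0$. The other letters are tangent to $Y$ and restrict to the letters of $Y$. So the remaining steps restrict to the construction on $Y$.

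Consequently, the invariant on $\widehat Y$ is $(1,\omega)$, where $\omega$ is the invariant on $Y$. The centre on $\widehat Y$ is generated by $v_0$ in degree $1$ and by the generators of the centre on $Y$. In the charts of Section \ref{sec:blowup}, this means that $Y'=\{v_0'=0\}\subset\widehat Y'$. By \eqref{eq:delta2} and Lemma \ref{lem:end}, the induction hypothesis holds again.

Thus both processes give the same $\mathcal X$. All later steps are intrinsic to $\mathcal X\to X$ and $\mathcal I$. This completes the proofs of Theorems \ref{thm:main1} and \ref{thm:main2}. \qed

\section{Smooth representation of $L^2$-forms}\label{sec:L2}

In this last section, we prove Theorem \ref{thm:main3}.

By \eqref{eq:minors}, the ideals $(m_j)$ are independent of the coordinates, and so they define global divisors $Z_j$. Embed $X$ locally into $\C^N$, with coordinates $w_1,\dots,w_N$, such that $h$ is the restriction of a smooth Hermitian metric. Then $\gamma\sim\sum_i|d(w_i\circ\pi)|^2$.

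The forms $d(w_i\circ\pi)$ and the forms $dz_j$ both generate $\NN$. So each system is a holomorphic linear combination of the other, with bounded coefficients on a small neighborhood $W$. This gives \eqref{eq:metric}. On $W\setminus E$, it follows that
\[
|\varphi|_\gamma^2\ \sim\ \sum_{I,J}\frac{|\varphi_{IJ}|^2}{|m_I\,m_J|^2},\qquad dV_\gamma\ \sim\ |dz_1\wedge\dots\wedge dz_n|^2 .
\]
Since the $\theta_j$ are a frame of $\Omega^1_M(\log E)$, the form $dz_1\wedge\dots\wedge dz_n$ is a unit times
\[
\frac{m_1\cdots m_n}{u_1\cdots u_s}\ du_1\wedge\dots\wedge du_s\wedge dv_1\wedge\dots\wedge dv_{n-s}.
\]
This proves \eqref{eq:norm}. \qed

\end{document}
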